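\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\bO}{\breve{\mathcal O}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathcal Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\La}{\Lambda}
\newcommand{\Wss}{\#W^{\mathrm{ss}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\length}{length}

\begin{document}
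\title{Degenerate intersections of CM cycles on Lubin--Tate spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Q.~Li expressed the intersection number of two quadratic CM cycles on a
Lubin--Tate space as an integral over $\GL_{2h}(F)$, assuming that the
integrand is bounded. We remove this assumption for all $h$, all Drinfeld
levels, all non-Archimedean local fields and all pairs of quadratic
extensions. The dimension of the intersection is the maximal corank of Li's
matrix, which answers a question of Li. If this dimension is positive the
integral diverges, and we prove that its analytic continuation is the
contribution of a supersingular point to the excess intersection number on
any global model. A pole occurs, and has to be subtracted, exactly when the
cycles meet in the generic fiber. If there is no pole and $F$ is $p$-adic,
the same value is the $p$-adic limit of the lengths of nearby proper
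intersections.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
This article is about pairs of quadratic CM cycles on a Lubin--Tate space
that do not meet properly. Q.~Li \cite[Theorem 1.5]{Li} expressed the
intersection number of two such cycles, on every Drinfeld level, as an
integral over $\GL_{2h}(F)$. His hypothesis is that the integrand be bounded.
Howard and Li \cite{HL} wrote the integrand as a resultant for any two
separable quadratic extensions, Mihatsch \cite{Mi} reproved the formula for an
unramified extension by non-Archimedean analysis, and Li and Mihatsch
\cite{LM} treated non-basic isogeny classes. These later works concern regular
semisimple pairs, whose intersections are proper.

The numbers in question are local terms of a height pairing on unitary Shimura
varieties, proposed by W.~Zhang (see \cite[\S1.1]{Li}). In that pairing
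properness can fail in two ways. The cycles may meet in the generic fiber, as
they do in a self-intersection. For $h\ge2$ they may also be disjoint in the
generic fiber and share a subvariety of positive dimension in the special
fiber. As far as we know, such terms have been computed only for $h=1$, by
adjunction on an arithmetic surface (see \cite[Chapter III]{GZ} and
\cite[\S9]{YZ}). We show that Li's integral, continued analytically, computes
them for every $h$.

\subsection{Main results --- the local formula}\label{ss:local}
Let $F$ be a non-Archimedean local field with uniformizer $\pi$ and residue
field $\FF_q$ of characteristic $p$. Let $\bO$ be the ring of integers of its
completed maximal unramified extension, with residue field $\FF$. Put $n=2h$.
Let $\mathcal G$ be the one-dimensional formal $\OO_F$-module of height $n$
over $\FF$, and let $D=\End(\mathcal G)\otimes F$. For a square matrix $A$
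over $D$ we write $\deg A=|\mathrm{Nrd}\,A|_F^{-1}\in(0,\infty]$.

Let $K_1,K_2$ be quadratic field extensions of $F$, separable or not. Give
$V=F^n$ a $K_1$-structure and an unrelated $K_2$-structure, and put
$G=\GL_F(V)$, $H_i=\GL_{K_i}(V)$. For a lattice $\La\subset V$ and $N\ge0$,
let $U(\La,N)$ be the kernel of $\GL(\La)\to\GL(\La/\pi^N)$. If $\La$ is
$\OO_{K_i}$-stable, let $U_i(\La,N)=H_i\cap U(\La,N)$. We call these groups
principal, and normalize Haar measures by
\[
\Vol U(\La,N)=q^{-n^2N},\qquad \Vol U_i(\La,N)=q^{-nhN}\qquad(N\ge1).
\]

Fix principal groups $U=U(\La_0,N_0)$ and $U_i\subset H_i\cap U$. Let $\M_U$
be the spectrum of the deformation ring of $\mathcal G$ with Drinfeld level
$U$, and let $\N_{i,U_i}$ be its analogue for a formal $\OO_{K_i}$-module of
height $h$. They are regular, of dimensions $n$ and $h$. A CM cycle is a
finite morphism $\N_{i,U_i}\to\M_U$ which forgets the $\OO_{K_i}$-action,
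passes to the isogenous module belonging to $\La_0$, and identifies the
special fiber of that module with $\mathcal G$. These are the maps
$\eta(\varphi_i,\tau_i)$ of \cite[\S2]{Li}. Their Hecke translates are
combinations of cycles of the same kind \cite[\S6.2]{Li}, so we omit Hecke
operators. A CM cycle determines an embedding $K_i\subset D$, and every
embedding occurs. We fix two CM cycles and put
\[
W=\N_{1,U_1}\times_{\M_U}\N_{2,U_2}.
\]

For $k\in G$ consider the map of $h$-dimensional right $D$-spaces
\[
R(k):\Hom_{K_1}(V,D)\longrightarrow\Hom_F(V,D)/\Hom_{K_2}(V,D),
\qquad x\longmapsto x\circ k,
\]
and let $e(k)=\dim_D\ker R(k)$. Choose an $\OO_{K_1}$-lattice $\La_1$ and an
$\OO_{K_2}$-lattice $\La$. Write $R(k)$ in $\OO_D$-bases of
$\Hom_{\OO_{K_1}}(\La_1,\OO_D)$ and of the image of
$\Hom_{\OO_F}(\La,\OO_D)$, and define
\begin{equation}\label{eq:zeta}
\rho(k)=\Big(\frac{\Vol\La}{\Vol\La_1}\Big)^{h}\deg R(k),\qquad
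\Z(s)=\frac1{\Vol U_1\Vol U_2}\int_U\rho(k)^{1-s}\,dk\quad(\Re s>1).
\end{equation}
The function $\rho$ is Li's integrand (see \S\ref{ss:integrand}), and his
hypothesis says that $e=0$ on $U$.

\begin{thm}\label{thm:A}
For any two CM cycles the following hold.
\begin{enumerate}
\item $\dim W=\max_{k\in U}e(k)$.
\item There is an equality in $[0,\infty]$,
\[
\length\OO_W=\frac1{\Vol U_1\Vol U_2}\int_U\rho(k)\,dk .
\]
\item $\Z(s)$ is a rational function of $q^{-s}$ with at most a simple pole at
$s=0$. The pole occurs if and only if the generic fiber of $W$ is non-empty.
\end{enumerate}
\end{thm}

If $e=0$ on $U$ and the $K_i$ are separable, then (2) is Li's theorem. By (1),
his hypothesis is necessary for properness. In particular, an intersection of
infinite length on the infinite level, which means $e(1)>0$, has infinite
length on every finite level. This was asked in \cite[Remark 4.2]{Li}.

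When both sides of (2) are infinite, the rational number $\Z(0)$ may be
negative. It is nevertheless determined by proper intersections. For
$\gamma\in\OO_D^\times$, let $W_\gamma$ be the intersection obtained after
translating the second cycle by $\gamma$. It is Artinian for a dense set of
$\gamma$.

\begin{thm}\label{thm:B}
Suppose that $F$ has characteristic $0$ and that $W$ has empty generic fiber.
As $\gamma\to1$ through elements for which $W_\gamma$ is Artinian,
\[
\length\OO_{W_\gamma}\longrightarrow\Z(0)\qquad\text{in }\QQ_p .
\]
\end{thm}

\subsection{Main results --- excess intersection numbers}
An intersection of positive dimension acquires an Euler characteristic once it
is part of a projective scheme. We therefore allow $\M_U$ and $\N_{i,U_i}$ to
come from \emph{global models}. These are quasi-projective $\bO$-schemes with
a $\pi$-divisible module that is a universal deformation at each closed point
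of the special fiber (\S\ref{s:models}). The standard examples are unitary
Shimura varieties at split primes \cite{HT} and moduli spaces of
$\mathcal D$-elliptic sheaves \cite{LRS}. Completing at a supersingular point
gives the situation of \S\ref{ss:local}.

Let $W$ now be a connected component of $\N_{1,U_1}\times_{\M_U}\N_{2,U_2}$.
Assume that it is projective over $\bO$ and that its set $W^{\mathrm{ss}}$ of
supersingular points is non-empty. The subalgebra $B\subset D$ generated by
$K_1$ and $K_2$ is the same at all these points, and so is $\Z(s)$. Put
\[
\mu=n/\dim_FB,\qquad
\T_i=\mathcal{T}or_i^{\M_U}(\OO_{\N_{1,U_1}},\OO_{\N_{2,U_2}})|_W .
\]

\begin{thm}\label{thm:C}
\begin{enumerate}
\item If $W$ has empty generic fiber, then
\[
\chi(W):=\sum_{i,j}(-1)^{i+j}\length H^j(W,\T_i)=\Wss\cdot\Z(0).
\]
\item Otherwise $B$ is a field, and $\T_1$ is a vector bundle of rank $\mu$ on
the generic fiber. Let $\chi(W)$ be the Euler characteristic relative to its
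canonical integral structure (\S\ref{ss:relative}). Then
\[
\chi(W)=\Wss\cdot\lim_{s\to0}\big(\Z(s)-C\cdot L(s)\big),\qquad
L(s)=t_B^{-\mu^2s}\prod_{j=0}^{\mu-1}\zeta_B(\mu s-j).
\]
Here $C$ is the unique constant for which the limit exists, $\zeta_B$ is the
local zeta function of $B$, and $t_B$ is the order of the torsion subgroup of
\[
\End_{\OO_F}(\OO_B)\big/\big(\End_{\OO_{K_1}}(\OO_B)+\End_{\OO_{K_2}}(\OO_B)\big).
\]
\end{enumerate}
\end{thm}

Some normalization is unavoidable in (2). For $h=1$ it is the choice of a
tangent vector, as in \cite{GZ}. We do not treat components without
supersingular points, which do not meet any Lubin--Tate space, and we do not
prove Theorem \ref{thm:B} in positive characteristic.

\subsection{Outline of contents}
As in \cite{Li}, we pass to a high level, where Lubin--Tate space resembles a
power of $\mathcal G$, and descend by the projection formula. Li compares the
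two on an infinitesimal neighborhood of the closed point, which cannot contain
an intersection of positive dimension. We choose instead a level adapted to
the kernel of $R(k)$, and there we determine the whole intersection.

After the definitions in \S\ref{s:models}, we cut $U$ into adapted cosets and
integrate over them in \S\ref{s:zeta}. In \S\ref{s:linear} we show that linear
conditions on a level structure define regular subschemes. In \S\ref{s:high}
we deduce that the intersection attached to an adapted coset is a local
complete intersection whose excess bundle is a sum of Hodge lines. Hasse
invariants compute its degree, and their weights turn out to be the
denominators of $\Z(s)$. Theorems \ref{thm:A} and \ref{thm:C} are proved in
\S\ref{s:proof}, and Theorem \ref{thm:B} in \S\ref{s:padic}.

\section{CM cycles on local and global models}\label{s:models}

\subsection{Models and their levels}
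\begin{defi}
A \emph{model} of height $n$ over $F$ is a regular flat $\bO$-scheme $\M$ of
pure dimension $n$ with a $\pi$-divisible $\OO_F$-module $X$ of height $n$,
\'etale on the generic fiber. At each closed point $z$ of the special fiber we
require that $X_z$ be one-dimensional and that $X$ be its universal
deformation over $\widehat\OO_{\M,z}$. We consider the \emph{local} model,
which is the spectrum of the deformation ring of $\mathcal G$, and
\emph{global} models, which are quasi-projective over $\bO$. The point $z$ is
\emph{supersingular} if $X_z$ is connected.
\end{defi}

For an open subgroup $U'\subset\GL(\La_0)$, the $U'$-orbits of isomorphisms
$\alpha:\La_0\to T_\pi X$ form a finite \'etale cover of the generic fiber.
Let $\M_{U'}$ be the normalization of $\M$ in it. We use the following results
of Drinfeld (\cite[\S\S4--5]{Dr}, \cite[\S II.2]{HT}). They hold for
$\La=\La_0$ and $N\ge1$, and for any lattice $\La$ once $N$ is large.

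\begin{enumerate}
\item[(D1)] The scheme $\M_{U(\La,N)}$ is regular. It carries a module
$X_\La$, quasi-isogenous to $X$, with Tate module $\alpha(\La)$, and a
Drinfeld level structure $x_N:\La\to X_\La[\pi^N]$ extending
$\pi^{-N}\alpha$. Its completed local rings in the special fiber are the
deformation rings of $(X_\La,x_N)$. For a submodule $S\subset\La/\pi^N$ the
divisor $\sum_{v\in S}[x_N(v)]$ is a finite flat submodule of $X_\La$.
\item[(D2)] Over $\M_{U(\La,N)}$, the scheme $\M_{U(\La,N+1)}$ is the
$\Hom(\La,X_\La[\pi])$-torsor of solutions of $\pi x_{N+1}=x_N$.
\end{enumerate}
The case of general $\La$ follows from that of $\La_0$. Indeed, the isogenies
between $X$ and $X_\La$ identify the two towers of deformation rings
equivariantly, and each ring, being normal, is a ring of invariants of its
tower.

The same applies to a model $\N_i$ of height $h$ over $K_i$, with $K_i$-linear
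trivializations $\alpha_i$. As $\bO$-algebras, its deformation rings classify
the deformations as an $\OO_F$-module to which the $\OO_{K_i}$-action lifts
and on which the level structure is $\OO_{K_i}$-linear.

\subsection{CM cycles}
\begin{defi}
A \emph{CM cycle} is a finite $\bO$-morphism $\N_{i,U_i}\to\M_U$ together with
an $\OO_F$-linear quasi-isogeny from the module on $\N_i$ to the pullback of
$X$ which carries the orbit $\alpha_iU_i$ into $\alpha U$.
\end{defi}

From now on $W$ is as in Theorem \ref{thm:A} or as in Theorem \ref{thm:C}. In
both cases it is connected and its closed points lie in the special fiber.

By rigidity, an endomorphism of $X|_W$ that vanishes at a closed point
vanishes on the local ring there, hence at all points of every irreducible
component through it. By connectedness it is zero. So $\End(X|_W)\otimes F$
embeds into $D$ at each supersingular point. Therefore $K_1$ and $K_2$
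generate the same division algebra $B$ at all these points, and $B$ acts on
$X|_W$ by quasi-endomorphisms.

Let $k\in U$ and let $U'\subset U$ be open. For open subgroups
$U_1'\subset U_1\cap kU'k^{-1}$ and $U_2'\subset U_2\cap U'$, the rules
$\alpha=\alpha_1k$ and $\alpha=\alpha_2$ define finite maps
$\N_{i,U_i'}\to\M_{U'}$. We denote by
\[
W(kU';U_1',U_2')\subset\N_{1,U_1'}\times_{\M_{U'}}\N_{2,U_2'}
\]
the preimage of $W$. It is finite over $W$ and \'etale over its generic fiber.

\begin{lem}\label{lem:cover}
Each supersingular point of $W$ has exactly one preimage in
$W(kU';U_1',U_2')$. If finitely many cosets $kU'$ cover $U$, then the
corresponding schemes cover $W$.
\end{lem}
\begin{proof}
A connected module over $\FF$ has only the zero level structure, which gives
the first claim. For the second, take a normal open subgroup $U''$ of $U$
contained in all the $U'$. Lift the two components of a geometric point of $W$
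to very small levels. Their images in $\M_{U''}$ agree in
$\M_U=\M_{U''}/U$, so they differ by an element of $U$. This element lies in
one of the cosets.
\end{proof}

\section{Computation of the zeta integral}\label{s:zeta}

Let $\OO_B$ be the maximal order of $B$, let $\Pi$ be a uniformizer of it, and
put $Q=\#(\OO_B/\Pi)$. Define $\epsilon$ by $\pi\OO_B=\Pi^\epsilon\OO_B$. Then
\[
\deg\Pi=Q^\mu,\qquad Q^{\mu\epsilon}=q^n .
\]

\subsection{The integrand}\label{ss:integrand}
If $\La_1$ or $\La$ is moved by an element of $H_1$ or $H_2$, then
\eqref{eq:zeta} multiplies $\rho$ by a positive character of that group. This
character is trivial on the scalar $\pi$, hence trivial. So $\rho$ is
independent of the lattices. Since $R(k)$ is the base change of the same map
with $B$ in place of $D$, the functions $e$ and $\rho$ depend only on $V$ and
on $K_1,K_2\subset B$.

In the notation of \cite[\S5]{Li}, the first $h$ columns of
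$\Delta(\varphi_i,\tau_i)$ are a basis of $\Hom_{K_i}(V,D)$. Thus both $\rho$
and Li's $|\mathrm{Disc}_{K_1/F}|^{-h^2}|\mathbf R|^{-1}$ are the degree of
the $n\times n$ matrix formed by the two bases, one of them translated by the
variable of integration. The discriminant comes from \cite[Lemma 5.10]{Li},
and Li's equi-height condition accounts for the volumes of the lattices.

\subsection{Adapted cosets}
Let $V_k$ be $V$ with its $K_2$-structure and with $b\in K_1$ acting as
$k^{-1}bk$. Then $e=e(k)$ is the dimension of the right $B$-space of maps
$V_k\to B$ that are linear for both fields. A basis of this space gives a map
$\lambda:V_k\to B^e$. Its image is a left $B$-subspace on which no non-zero
linear form vanishes, so $\lambda$ is onto. In particular $e\le\mu$.

Let $k\in U$. Choose an $\OO_{K_2}$-lattice $\La$ with
$\lambda(\La)=\OO_B^e$, for example the intersection of a large lattice with
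$\lambda^{-1}(\OO_B^e)$. Let $\La_1=\OO_{K_1}\La\subset V_k$, so that
$\lambda(\La_1)=\OO_B^e$, and choose $a\ge0$ with $\pi^a\La_1\subset\La$. If
$e=\mu$, then $V_k$ is a $B$-space; in that case we choose $\lambda$ so that
$\La=\La_1=\OO_B\La_0$, and take $a=0$.

Restriction defines a map of free right $\OO_B$-modules of rank $h$,
\[
r:\LL_1=\Hom_{\OO_{K_1}}(\La_1,\OO_B)\longrightarrow
\LL_2=\Hom_{\OO_F}(\La,\OO_B)/\Hom_{\OO_{K_2}}(\La,\OO_B).
\]
The components of $\lambda$ are a basis of its kernel. By elementary divisors
we can choose bases, that of $\LL_1$ ending with these components, in which
\[
r=\mathrm{diag}(r_1,\dots,r_{h-e},0,\dots,0),\qquad r_j\ne0 .
\]
Choose $c\ge0$ with $\pi^c\in r_j\OO_B$ for all $j$, and put
$d=[\La_1:\La]^{-h}\prod_j\deg r_j$. If $e=\mu$, then $d=t_B^{\mu^2}$.

We call $\Omega=kU(\La,N)$ an \emph{adapted coset} if $N$ is large enough for
the arguments below. All the lower bounds imposed on $N$ will depend only on
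$(\La,k\La_1,a,c)$. If $e=\mu$, we also ask that $\La=\OO_B\La_0$ in $V_{k'}$
for every $k'\in\Omega$ with $e(k')=\mu$.

\begin{lem}\label{lem:partition}
The group $U$ is a finite disjoint union of adapted cosets.
\end{lem}
\begin{proof}
We prove this for each compact open subset of $U$, by induction on the maximum
of $e$ on it. The set $\Sigma$ where the maximum is attained is compact, and
the kernel of $R$ varies continuously on $\Sigma$. For $k'\in\Sigma$ near a
given $k\in\Sigma$ we may therefore take $\lambda'$ near $\lambda$ and keep
$\La,\La_1,a,c$, with $k'\La_1=k\La_1$. Cover $\Sigma$ by finitely many
disjoint compact open sets on which these data are constant, and cut each into
cosets of its $U(\La,N)$ with $N$ large. The cosets meeting $\Sigma$ are
adapted. On what remains, the maximum of $e$ is smaller.
\end{proof}

\begin{prop}\label{prop:integral}
On an adapted coset $\Omega$ the maximum of the function $e$ is $e(k)$, and
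\[
\int_\Omega\rho^{1-s}=q^{-n^2N}\big(d\,q^{nNe}\big)^{1-s}\,\Phi_e(s),\qquad
\Phi_e(s)=\prod_{i=1}^e\frac{1-Q^{-i}}{1-Q^{\mu(1-s)-i}} .
\]
At $s=0$ the integral converges if and only if $e=0$.
\end{prop}
\begin{proof}
For $\xi\in\pi^N\End(\La)$, the map $R(k(1+\xi))$ sends $x\in\LL_1$ to the
class of $x(1+\xi)|_\La$. With $r_0=\mathrm{diag}(r_1,\dots,r_{h-e})$ its
matrix is
\[
\begin{pmatrix}r_0+\xi_{11}&\xi_{12}\\ \xi_{21}&\xi_{22}\end{pmatrix},
\]
where the $\xi_{ij}$ are linear in $\xi$ and divisible by $\pi^N$. For $N>c$
the first block is invertible of degree $\deg r_0$. So the corank is at most
$e$, and $\rho=d\deg S(\xi)$, where
$S(\xi)=\xi_{22}-\xi_{21}(r_0+\xi_{11})^{-1}\xi_{12}$.

Since $\lambda(\La)=\OO_B^e$, the maps $\lambda\xi$ exhaust
$\pi^N\Hom(\La,\OO_B^e)$. Hence $\xi\mapsto\xi_{22}$ is onto
$\pi^NM_e(\OO_B)$. Fix a linear section of it. The second term of $S$ is a
strict contraction for the $\pi$-adic metrics, so $S$ maps each translate of
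the section isometrically onto $\pi^NM_e(\OO_B)$. Thus $S(\xi)$ is uniformly
distributed there.

It remains to recall why $\int_{M_e(\OO_B)}(\deg b)^{1-s}db=\Phi_e(s)$. The
first column of $b$ has valuation $v$ with probability $(1-Q^{-e})Q^{-ev}$.
Move it by $\GL_e(\OO_B)$ to $\Pi^v$ times the first basis vector, sum over
$v$, and apply induction to the remaining block. If $e\ge1$ then $\mu\ge1$,
and the geometric series for $i=1$ diverges at $s=0$.
\end{proof}

\section{Linear conditions on level structures}\label{s:linear}

Let $X_z$ be a one-dimensional $\pi$-divisible module of height $n$ over $\FF$
with an action of $\OO_B$. Let $\lambda:\La\to\OO_B^e$ be any
$\OO_F$-linear surjection from a lattice in $V$. Suppose given a Drinfeld
level structure of the form $x_N=y\circ\lambda$, with $y$ linear over
$\OO_B$. Let $(A_N,\m_N)$ be the deformation ring of the $\OO_F$-module $X_z$
with this level structure. Let $J_N\subset A_N$ be the ideal of the locus on
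which the $\OO_B$-action lifts and $x_N$ keeps this form.

\begin{lem}\label{lem:linear}
For $N\ge2$ we have $J_{N-1}A_N\subset\m_NJ_N$, and $A_N/J_N$ is regular of
dimension $e$.
\end{lem}
\begin{proof}
By (D2), $A_N/\m_{N-1}A_N$ is a local ring of $X_z[\pi]^n$, so it has
embedding dimension $n$. As $A_N$ is regular of dimension $n$, we get
$\m_{N-1}\subset\m_N^2$, and the tangent space of $A_N$ is
$\Hom(\La,\operatorname{Lie}X_z)$.

Write $\La=\ker\lambda\oplus\OO_B^e$. For $b\in\OO_B^\times$ let
$g_b=(1,b)\in\GL(\La)$. Since $bx_N=x_Ng_b$ at $z$, the pair $(b,g_b)$ defines
an $\bO$-automorphism $\sigma_b$ of $A_N$ preserving $A_{N-1}$. Its fixed
locus is where $b$ lifts and $bx_N=x_Ng_b$. The ring $\OO_B$ is generated by
its units. Hence $J_N$ is generated by the elements $\sigma_bf-f$ and by the
coordinates of the points $x_N(v)$, $v\in\ker\lambda$, of the formal group.
If $f\in\m_{N-1}\subset\m_N^2$, then $\sigma_bf-f\in\m_NJ_N$ by the product
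rule. The coordinate of $x_{N-1}(v)=[\pi]x_N(v)$ also lies in $\m_NJ_N$. This
proves the inclusion.

Modulo $J_{N-1}$ the ring $\OO_B$ acts on the deformation $X$, and $x_N$ is a
point of $\Hom_{\OO_F}(\La,\OO_B)\otimes_{\OO_B}X$. Since $\lambda$ is onto,
its components are part of a basis of the first factor. In this basis
$x_N=(x',y)\in X^{n-e}\times X^e$, and $J_N$ is defined by $x'=0$. By the
inclusion and Nakayama's lemma, lifts of the $n-e$ coordinates of $x'$
generate $J_N$. They are independent on the tangent space.
\end{proof}

For the cycle $\N_2$ itself we need a sharper statement. Let $\La$ be an
$\OO_{K_2}$-lattice. Write $\M_N$ and $\N_{2,N}$ for the levels $U(\La,N)$ and
$U_2(\La,N)$. By (D1), the map $\N_{2,N}\to\M_N$ induces surjections of
regular completed local rings; denote their kernels by $\mathfrak a_N$. So
near the special fiber it has a conormal bundle $\CC_{\La,N}$ of rank $h$. Put
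\[
X'=\Hom_{\OO_F}(\La,X_\La)/\Hom_{\OO_{K_2}}(\La,X_\La)\cong X_\La^h,
\]
and let $\omega_{X'}$ be the cotangent bundle of $X'$ along zero, taken on the
special fiber.

\begin{lem}\label{lem:conormal}
For large $N$, the pullback of $\CC_{\La,N-1}$ maps isomorphically onto
$\pi\CC_{\La,N}$, and $\CC_{\La,N}/\pi=\omega_{X'}$. In particular
$\mathfrak a_{N-1}\subset\mathfrak a_N^2+\pi\mathfrak a_N$.
\end{lem}
\begin{proof}
The cokernel of the map is the conormal sheaf of $\N_{2,N}$ in
$\M_N\times_{\M_{N-1}}\N_{2,N-1}$. By (D2), the class of $x_N$ is a flat
morphism from the latter scheme to $X'[\pi]$, and $\N_{2,N}$ is the preimage
of zero. So the cokernel is $\omega_{X'}$, which is locally free of rank $h$
on the special fiber. As $\CC_{\La,N}$ has rank $h$, the kernel of
$\CC_{\La,N}\to\omega_{X'}$ is $\pi\CC_{\La,N}$. Finally, a surjection between
bundles of the same rank is an isomorphism.
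\end{proof}

\section{The intersection on an adapted level}\label{s:high}

Fix $k\in U$ and the data of \S\ref{s:zeta}, and let $N$ vary. Let $\N_{1,N}$
have level $U_1(k\La_1,N+a)$, and let
$W_N\subset\N_{1,N}\times_{\M_N}\N_{2,N}$ be the scheme attached to the coset
$kU(\La,N)$. In this section $X$ means $X_\La$, with level structure
$x:\La\to X[\pi^N]$ and Hodge line bundle $\omega$ on the special fiber. Let
$X_1$ be the module on $\N_{1,N}$, with level structure
$x_1:\La_1\to X_1[\pi^{N+a}]$. Over a flat base, a quasi-isogeny is a
homomorphism as soon as it is one on the generic fiber. So multiplication by
$\pi^a$ on $V$ gives an isogeny $\psi:X_1\to X$, and by (D1)
\begin{equation}\label{eq:psi}
x=\psi x_1|_\La,\qquad
\ker\psi=\sum_{v\in\La/\pi^a\La_1}[\pi^Nx_1(v)],\qquad
\deg\psi=\frac{q^{na}}{[\La_1:\La]} .
\end{equation}

\subsection{The structure theorem}
\begin{thm}\label{thm:structure}
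The following hold once $N$ exceeds a bound depending only on
$(\La,k\La_1,a,c)$.
\begin{enumerate}
\item The ring $\OO_B$ acts on $X_1$ and $X$ over $W_N$.
\item Let $Y\subset W_N$ be the locus where $x_1=y\circ\lambda$ with $y$
linear over $\OO_B$. Its completed local rings are the regular rings of Lemma
\ref{lem:linear}, formed for $X_1$ and $\La_1$. There is a finite flat map
$W_N\to Y$ of degree $(\deg\psi)^{h-e}\prod_j\deg r_j$, compatible with $X$.
\item The Tor sheaves on $W_N$ are the exterior powers of a subbundle
$\E_N\subset\CC_{\La,N}|_{W_N}$ of rank $e$, and
$\E_N/\pi\cong\omega^{\oplus e}$.
\end{enumerate}
\end{thm}
\begin{proof}
We start with two observations. Wherever $\OO_B$ acts on $X_1$ and $X$, we can
write
\[
x_1=(x',y)\in\LL_1\otimes_{\OO_B}X_1=X_1^{h-e}\times X_1^e .
\]
The class of $x$ in $X'=\LL_2\otimes_{\OO_B}X$ is then
$(r_1\psi x_1',\dots,r_{h-e}\psi x_{h-e}',0,\dots,0)$. So $x$ is
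$\OO_{K_2}$-linear if and only if
\begin{equation}\label{eq:equations}
r_j\psi x_j'=0\qquad(1\le j\le h-e),
\end{equation}
and these equations imply $\pi^{a+c}x'=0$.

Next, suppose that $\OO_B$ acts on $X_1$ and that the level-$a$ structure
$\pi^Nx_1$ has the form $y\circ\lambda$. Since $\lambda(\La)=\OO_B^e$, formula
\eqref{eq:psi} shows that $\ker\psi$ is a multiple of
$\sum_{b\in(\OO_B/\pi^a)^e}[y(b)]$. This divisor is stable under
$\OO_B^\times$. Hence $\OO_B$ acts on $X$ as well.

\smallskip\noindent\textbf{Step 1: Closed points.}
Choose $t$, independent of $N$, such that $\pi^t\OO_B$ acts on $X_1$ over
$W_N$. This is possible because $B$ acts over $W$. Let $z\in W_N$ be closed.
On the connected parts of $X_{1,z}$ and $X_z$ the ring $\OO_B$ acts, since
their endomorphism rings are the maximal orders of division algebras.

Let $T_1$ and $T$ be the Tate modules of the \'etale parts. Identify their
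rational spans by $\pi^{-a}\psi$, so that $\pi^aT_1\subset T\subset T_1$, and
put $\widetilde T=\OO_BT_1$. Lift $x_1$ to an $\OO_{K_1}$-linear surjection
$\tau:\La_1\to T_1$. Then $\tau(\La)=T$, and $\tau|_\La$ is
$\OO_{K_2}$-linear modulo $\pi^NT$. So $\tau\in\LL_1\otimes\widetilde T$
satisfies $r\tau\in\pi^N\LL_2\otimes\widetilde T$. It follows that
$\tau\equiv\eta\lambda$ modulo $\pi^{N-c}\widetilde T$ for some
$\OO_B$-linear $\eta:\OO_B^e\to\widetilde T$. If $N>a+c+t$, then
$\pi^{N-c}\widetilde T\subset\pi T$, and Nakayama's lemma gives
$T=T_1=\eta(\OO_B^e)$. Thus $\OO_B$ acts on $X_{1,z}$ and $X_z$.

\smallskip\noindent\textbf{Step 2: Lifting the action.}
By Step 1 and \eqref{eq:equations}, the structure $\pi^{a+c}x_1$ of level
$M=N-c$ has the form $y\circ\lambda$ at $z$. So the ideals $J_M$ and $J_{M-1}$
of \S\ref{s:linear} are defined for $X_{1,z}$. Assume $M\ge a+2$, and let
$A=\widehat\OO_{W_N,z}$. Over $A/J_{M-1}A$ the ring $\OO_B$ acts on $X_1$, and
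hence on $X$. Therefore \eqref{eq:equations} holds there, and
$\pi^{a+c}x'=0$. Together with Lemma \ref{lem:linear} this gives
\[
J_MA\subset J_{M-1}A\subset\m_AJ_MA .
\]
Hence $J_MA=0$, which proves (1). Fix $N_1$ such that (1) holds for
$N\ge N_1$.

\smallskip\noindent\textbf{Step 3: The scheme $W_N$.}
Let $N>N_1+a+c$. By (D2), $W_N$ is the scheme over $W_{N_1}$ of pairs $(x',y)$
that satisfy \eqref{eq:equations} and whose $\pi^{N-N_1}$-multiple is the
given level structure. Since $\pi^{N-N_1}x'=0$, we obtain
\[
W_N=\Big(\prod_j\ker(r_j\psi)\Big)\times_{W_{N_1}}Y .
\]
The completion of $Y$ at a closed point is a closed subscheme of the locus
defined by $J_{N+a}$. Conversely, on that locus $\OO_B$ acts on $X_1$ and $X$,
the map $x_1$ is $\OO_{K_1}$-linear, and $x$ is $\OO_{K_2}$-linear. So the two
agree, and (2) follows.

\smallskip\noindent\textbf{Step 4: The excess bundle.}
In a completed local ring of $\N_{1,N}$, let $I_N$ and $I_{N-1}$ be the ideals
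generated by $\mathfrak a_N$ and $\mathfrak a_{N-1}$. The ideal $I_N$ defines
$W_N$. It is generated by $I_{N-1}$ and the $h-e$ equations
\eqref{eq:equations}, and $I_{N-1}\subset I_N^2+\pi I_N$ by Lemma
\ref{lem:conormal}. So it has $h-e$ generators. They form a regular sequence,
because $W_N$ has dimension $e$ by (2). Let $\E_N$ be the kernel of the
surjection from $\CC_{\La,N}|_{W_N}$ to the conormal bundle $I_N/I_N^2$ of
$W_N\to\N_{1,N}$. It has rank $e$, and the Koszul complex of $\mathfrak a_N$
identifies the Tor algebra with its exterior algebra.

Modulo $\pi$, that surjection is the map
$\omega_{X'}=\omega^{\oplus h}\to I_N/(I_N^2+\pi I_N)$ given by the class of
$x$ in $X'$. The last $e$ components of this class vanish modulo $I_{N-1}$.
So the last $e$ summands lie in $\E_N/\pi$, and they fill it by comparison of
ranks.
\end{proof}

\subsection{The degree of the Hodge bundle}
The next computation uses Hasse invariants on successive strata, as in
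\cite{It}, with $\Pi$ in place of $\pi$. We write $\omega$ additively in
intersection numbers.

\begin{prop}\label{prop:hodge}
If $e<\mu$, then $\pi=0$ on $Y$. If $e=\mu$, then $Y$ is flat over $\bO$ and
$B$ is a field. If $W$ is projective, then in these two cases respectively
\begin{align*}
\big((-\omega)^e\cdot Y\big)&=\Wss\,(q^{nN}\deg\psi)^e\,\Phi_e(0),\\
\big((-\omega)^{\mu-1}\cdot Y_\FF\big)&=\Wss\,q^{nN\mu}\,(n\log q)\,
\Res_{s=0}\Phi_\mu(s).
\end{align*}
\end{prop}
\begin{proof}
For a primitive vector $b\in\OO_B^e$, let $Y_b\subset Y$ be the locus
$y(b)=0$. It is the scheme of the same kind for the surjection
$\La_1\to\OO_B^e/\OO_Bb$. By Lemma \ref{lem:linear} it is a regular divisor,
and it contains all supersingular points.

At a geometric generic point of $Y$, the map $y$ sends
$(\OO_B/\pi^{N+a})^e$ onto the group of points of $X_1[\pi^{N+a}]$, which is
free over $\OO_B/\pi^{N+a}$. Its kernel is a direct summand with no primitive
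vector, so it is zero. Hence the generic \'etale height is $e\dim_FB$. This
equals $n$ exactly when $e=\mu$, which proves the assertions about $\pi$. If
$Y$ is flat, then $\OO_B$ acts faithfully on the one-dimensional Lie algebra
over a completed local ring, so $B$ is commutative.

Suppose that $W$ is projective. If $e=0$, then $Y$ is the reduced set of
supersingular points, as required. Let $e\ge1$. Finite flat subgroups over $Y$
are determined by their generic fibers. Therefore
\[
X[\Pi]=Q^{\mu-e}\sum_b[\psi y(b)],\qquad
b\in(\Pi^{N\epsilon-1}\OO_B/\pi^N\OO_B)^e .
\]
So the leading coefficient of $[\Pi]$ on the formal group of $X$ is a section
of $\omega^{\otimes(Q^{\mu-e}-1)}$ with divisor
\begin{equation}\label{eq:hasse}
Q^{\mu-e}\sum_{b\ne0}\{\psi y(b)=0\}.
\end{equation}
(For $e=\mu$ it is a function on each completed local ring.) Write
$b=\Pi^{N\epsilon-1}b_0$ with $b_0$ primitive. The kernel of
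$\psi\Pi^{N\epsilon-1}$ is a sum of $q^{nN}Q^{-\mu}\deg\psi$ sections $y(b')$,
counted with multiplicity. It is killed by $\pi^a\Pi^{N\epsilon-1}$, so each
$b'$ lies in $\Pi\OO_B^e$. Thus $\{\psi y(b)=0\}$ is the sum of the divisors
$Y_{b_0-b'}$, and \eqref{eq:hasse} is a sum of
\[
q^{nN}(1-Q^{-e})\deg\psi
\]
divisors attached to primitive vectors.

If $e<\mu$, it follows that $-\omega$ is rationally equivalent to a
combination of such divisors with total coefficient
$q^{nN}\deg\psi\cdot(1-Q^{-e})/(1-Q^{\mu-e})$. The first formula follows by
induction on $e$. If $e=\mu$, then $\psi=1$ and $Y_\FF$ is $\epsilon$ times
the divisor \eqref{eq:hasse}. The second formula follows from the first,
because $\Res_{s=0}\Phi_\mu=\Phi_{\mu-1}(0)(1-Q^{-\mu})/(\mu\log Q)$ and
$\epsilon\mu\log Q=n\log q$.
\end{proof}

\section{Proof of main theorems}\label{s:proof}

Fix a partition of $U$ into adapted cosets $\Omega$, and write $W_\Omega$ for
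the corresponding schemes $W_N$. They are non-empty and cover $W$, by Lemma
\ref{lem:cover}. By \S\ref{s:high}, the generic fiber $W_\eta$ is non-empty if
and only if $e=\mu$ for some $\Omega$. The cover is \'etale over $W_\eta$. So
$W_\eta$ is regular of dimension $\mu-1$, the sheaf $\E=\T_1|_{W_\eta}$ is a
subbundle of rank $\mu$ of the conormal bundle of the second cycle, and
$\T_i|_{W_\eta}=\bigwedge^i\E$.

\subsection{Relative Euler characteristics}\label{ss:relative}
Assume that $W$ is projective. This includes the case where $W$ is local and
Artinian. Let $G_0(W)$ be the Grothendieck group of coherent sheaves supported
on the special fiber, tensored with $\QQ$ and filtered by the dimension of
supports. We use two standard results.
\begin{enumerate}
\item[(K1)] A vector bundle $\mathcal V$ of rank $j$ acts on the graded pieces
of $G_0$ as multiplication by $j$. The class
$\sum(-1)^i\bigwedge^i\mathcal V$ lowers the filtration by $j$ and acts on the
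graded pieces as $c_j(\mathcal V^\vee)$ \cite[\S18.3]{Fu}.
\item[(K2)] Take two coherent sheaves on a regular scheme, and suppose that
the codimensions of their supports add up to more than its dimension. Then the
alternating sum of their Tor sheaves vanishes in the rational Grothendieck
group of the intersection of the supports \cite[\S5]{GS}.
\end{enumerate}
Embedding finite morphisms in projective spaces, one sees that (K2) also
applies to sheaves on two schemes finite over $\M_{U'}$, for principal $U'$,
and to their fiber product.

Let $\mathcal F,\mathcal F'$ be coherent sheaves on $W$ with an isomorphism on
$W_\eta$. Choose a coherent sheaf with maps to both which are isomorphisms on
$W_\eta$ and induce the given one. The class
$[\mathrm{coker}]-[\ker]$ of the first map, minus that of the second, is a
well-defined element $[\mathcal F:\mathcal F']$ of $G_0(W)$.

An \emph{integral structure} on $\E$ consists of a flat $\bO$-scheme
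$\widetilde W$, a projective morphism $g:\widetilde W\to W$ that is an
isomorphism on generic fibers, and a vector bundle $\E_0$ on $\widetilde W$
extending $\E$. We define
\[
\beta(W)=\sum_i(-1)^i\big[\T_i:Rg_*{\textstyle\bigwedge^i}\E_0\big]\in G_0(W),
\qquad\chi(W)=\chi(W,\beta(W)),
\]
where higher direct images are counted with their signs. If $W_\eta$ is empty,
this is the number in Theorem \ref{thm:C}(1). Pulling $\E_0$ back to a
modification of $\widetilde W$ does not change $\beta(W)$. Indeed, the
difference comes from $\sum(-1)^i\bigwedge^i\E_0$ times a class on
$\widetilde W_\FF$. That scheme has dimension $\mu-1$, so (K1) applies.

We now define the \emph{canonical} integral structure. At a geometric point of
$W_\eta$, let $\La$ be the lattice with $\alpha_2(\La)=\OO_B\alpha_2(\La_0)$.
Only finitely many $\La$ occur. Suppose that $U_2$ lies in $U(\La,N)$ for all
of them, with $N$ large. Then $\La$ is locally constant on $W_\eta$. On the
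part belonging to $\La$, the bundle $\E$ is a subbundle of the generic fiber
of $\pi^N\CC_{\La,N}$, a lattice independent of $N$ by Lemma
\ref{lem:conormal}. Let $\widetilde W$ be the disjoint union of the closures
of the resulting sections of the Grassmannians, and let $\E_0$ be the
tautological subbundle. For general $U_2$, we define $\chi(W)$ by shrinking
$U_2$ and dividing by the index. The formula to be proved shows that the
choice does not matter, so we assume that $U_2$ is small.

Give every $W(kU';U_1',U_2')$ the pulled back integral structure. On
$W_\Omega$ with $e=\mu$ it is $\pi^N\E_N$, up to a modification. Indeed, at a
point of the generic fiber we have $\alpha_2=\alpha_1k'$ with $k'\in\Omega$
and $e(k')=\mu$, so the lattice just defined is the lattice $\La$ of $\Omega$.
Theorem \ref{thm:structure}(3) now gives
\begin{equation}\label{eq:beta}
\beta(W_\Omega)=
\begin{cases}
(1-[\omega])^e\,[\OO_{W_\Omega}]&\text{if }e<\mu,\\
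\sum_i(-1)^iNi\,[\bigwedge^i\E_N/\pi]
=-N\mu\,[\omega](1-[\omega])^{\mu-1}[\OO_{W_\Omega}/\pi]&\text{if }e=\mu .
\end{cases}
\end{equation}
By (K1) these classes have dimension zero.

\subsection{Descent to the given level}
The following argument adapts \cite[\S6.1]{Li}.

\begin{prop}\label{prop:additive}
We have $\Vol U_1\Vol U_2\cdot\chi(W)=\sum_\Omega q^{-nh(2N+a)}\chi(W_\Omega)$.
\end{prop}
\begin{proof}
Choose $U''=U(\La_0,N'')$ inside all the groups $U(\La,N)$. Choose principal
$U_i''\subset U''$ inside all the levels used for $\N_i$, and write $\M''$,
$\N_i''$ for the corresponding schemes. For a coset $kU'$ with $U'$ principal
and $U''\subset U'\subset U$, let $\beta''(kU')\in G_0(W)$ be the direct image
of $\beta(W(kU';U_1'',U_2''))$. We claim that
\begin{equation}\label{eq:additive}
\beta''(kU')=\sum_{u\in U'/U''}\beta''(kuU'').
\end{equation}
Finite surjections between our regular schemes are flat. So the Tor sheaves of
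$\N_1''$ and $\N_2''$ over $\M_{U'}$ are those of
$P=\N_1''\times_{\M_{U'}}\M''$ and $\N_2''$ over $\M''$. The cover
$\M''\to\M_{U'}$ is Galois on the generic fiber, which yields an exact
sequence
\[
0\to\OO_P\to\bigoplus_{u\in U'/U''}\OO_{\N_1''}\to\mathcal Q\to0
\]
with $\mathcal Q$ supported on the special fiber, in dimension at most $h-1$.
The integral structures of the terms on the right of \eqref{eq:additive}
together form one for the left. So the two sides differ by the alternating sum
of the Tor sheaves of $\mathcal Q$ and $\OO_{\N_2''}$. This vanishes by (K2).

By \eqref{eq:additive} we have $\beta''(U)=\sum_\Omega\beta''(\Omega)$. By
flat base change and the projection formula, $\beta''(\Omega)$ is the direct
image of $\beta(W_\Omega)$ tensored with a vector bundle, whose rank is the
product of the indices of $U_1''$ and $U_2''$ in the levels of $W_\Omega$.
Likewise $\beta''(U)=\beta(W)\otimes\mathcal V$, with $\mathcal V$ of rank
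$[U_1:U_1''][U_2:U_2'']$. Since the $\beta(W_\Omega)$ have dimension zero, so
does $\beta(W)\otimes\mathcal V$, and by (K1) so does $\beta(W)$. All these
bundles therefore act through their ranks. Take Euler characteristics and
multiply by $\Vol U_1''\Vol U_2''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $e<\mu$ on $\Omega$. By \eqref{eq:beta}, Theorem
\ref{thm:structure}(2), Proposition \ref{prop:hodge} and \eqref{eq:psi},
\begin{align*}
q^{-nh(2N+a)}\chi(W_\Omega)
&=\Wss\,q^{-n^2N-nha}(\deg\psi)^h\prod_j\deg r_j\cdot q^{nNe}\Phi_e(0)\\
&=\Wss\,q^{-n^2N}d\,q^{nNe}\Phi_e(0).
\end{align*}
By Proposition \ref{prop:integral} this is $\Wss$ times the value of
$\int_\Omega\rho^{1-s}$ at $s=0$. Summing over $\Omega$ proves (1).

If $e=\mu$, put $C_\Omega=q^{-n^2N}d\,q^{nN\mu}$. The same results give
\begin{align*}
q^{-2nhN}\chi(W_\Omega)
&=\Wss\,C_\Omega\,(-nN\mu\log q)\Res_{s=0}\Phi_\mu(s)\\
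&=\Wss\lim_{s\to0}\Big(\int_\Omega\rho^{1-s}-C_\Omega\,d^{-s}\Phi_\mu(s)\Big).
\end{align*}
Since $d=t_B^{\mu^2}$, the function $d^{-s}\Phi_\mu(s)$ is a constant multiple
of $L(s)$. Summing over $\Omega$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The finite cover by the $W_\Omega$ and Theorem \ref{thm:structure}(2) give
(1). If $\dim W>0$, both sides of (2) are infinite by Proposition
\ref{prop:integral}. If $\dim W=0$, the preceding proof applies with $\Wss=1$.
The higher Tor groups then vanish, because the two cycles are Cohen--Macaulay
modules of complementary dimensions \cite[Chapter V]{Se}. This proves (2).

Finally, $\Phi_e$ is holomorphic at $0$ for $e<\mu$, while $\Phi_\mu$ has a
simple pole there. It enters $\Z(s)$ with coefficients that are positive at
$s=0$, so the poles cannot cancel. This proves (3).
\end{proof}

\begin{exa}
Let $h=1$, let $K$ be unramified, and intersect the canonical lift with itself
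on level $0$. Write $k=k_++k_-\sigma$ with $k_\pm\in\OO_K$ and $\sigma$ the
conjugation. Then $\rho(k)=|k_-|_K^{-1}$, and
$\Z(s)=\zeta_K(s)-q/(q^2-1)$. Theorem \ref{thm:C}(2) says that the canonical
lattice $\pi\CC_{\La,1}$ has valuation $q/(q^2-1)$ relative to the conormal
line of level $0$. This can be seen directly. On level $1$ the cycle splits
into $q^2-q$ pairwise transversal branches of ramification index $q^2-1$. So
the conormal line of level $0$ has valuation $(q^2-q-1)/(q^2-1)$ in
$\CC_{\La,1}$.
\end{exa}

\section{The $p$-adic limit of proper intersection numbers}\label{s:padic}

In this section $F$ has characteristic $0$ and the models are local. Let
$\rho_\gamma$ be the integrand for the embeddings $K_1$ and
$\gamma K_2\gamma^{-1}$. Call $\gamma$ \emph{regular} if these generate an
algebra of dimension $2n$. This is a non-empty Zariski open condition. It
makes $\rho_\gamma$ finite on $G$, since the corresponding $\mu$ is $1/2$. By
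Theorem \ref{thm:A}, the length of $W_\gamma$ is locally constant wherever it
is finite. So Theorem \ref{thm:B} is the case $f=\mathbf 1_U$ of the following
statement.

\begin{prop}\label{prop:padic}
Let $f\in C_c^\infty(G,\QQ)$ vanish on the set $e=\mu$. As $\gamma\to1$
through regular elements, $\int f\rho_\gamma$ converges in $\QQ_p$ to the
value of $\int f\rho^{1-s}$ at $s=0$.
\end{prop}

We may apply the previous sections to each $V_k$, $k\in G$, in place of $V$.
This shows that the value at $s=0$ exists. It also shows, by Theorem
\ref{thm:A}(2), that for any fixed $f\in C_c^\infty(G,\QQ)$ the numbers
$\int f\rho_\gamma$ have bounded denominators. We combine this with the
scaling argument familiar from Shalika germs.

\begin{proof}
Write $K_i=F(j_i)$ with $j_i^2=d_i\in F^\times$. In any algebra containing
both fields put
\[
w=\tfrac12(j_1j_2+j_2j_1),\qquad j_3=j_2-wj_1/d_1 .
\]
Then $w$ commutes with $j_1,j_2$, the element $j_3$ anticommutes with $j_1$,
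and $j_3^2=d_2-w^2/d_1$.

\smallskip\noindent\textbf{Step 1: Resultants.}
Let $P_\gamma$ and $P_k$ be the reduced characteristic polynomials of $w$ in
$D$ and in $\End(V_k)$. Up to a factor locally constant in $(\gamma,k)$,
\begin{equation}\label{eq:resultant}
\rho_\gamma(k)=|\mathrm{res}(P_\gamma,P_k)|_F^{-1/4},
\end{equation}
where $\mathrm{res}$ is the resultant. This formula is due to \cite{Li,HL}; we
include a proof. The maps $\theta_i(x)=j_ixj_i^{-1}$ are involutions of
$\Hom_F(V_k,D)$, and $\theta_1-\theta_2$ sends the $\pm$-eigenspace of
$\theta_1$ to the $\mp$-eigenspace of $\theta_2$. One of its two blocks is
$2R(k)$. Left multiplication by $j_1j_2-j_2j_1\in D$ exchanges the eigenspaces
of each $\theta_i$, with the same degree for $i=1,2$, and intertwines the two
blocks up to sign. So for generic $(\gamma,k)$ we have
$\rho_\gamma(k)^2=\deg(\theta_2\theta_1-1)$ up to a factor that extends to a
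locally constant function. Now $\theta_2\theta_1$ is conjugation by $j_2j_1$,
a root of $T^2-2wT+d_1d_2$, and two such quadratics have resultant
$4d_1d_2(w-w')^2$. This gives \eqref{eq:resultant} generically, and then
everywhere by continuity.

\smallskip\noindent\textbf{Step 2: A slice.}
Let $w_0\in B$ be the value of $w$ for $\gamma=1$, and let $E=F(w_0)$.
Consider a pair $(j_1,j_2)$ for which the eigenvalues of $w$ are close to
conjugates of $w_0$. Hensel's lemma embeds $E$ in $F[w]$, in such a way that
$w-w_0$ has small eigenvalues. The pair is then equivalent to an action of $B$
together with a $\sigma$-semilinear operator $u$ with small eigenvalues, as
follows.
\begin{itemize}
\item If $B$ is not commutative, then $w_0^2\ne d_1d_2$. Let $B$ act through
$E$, $j_1$ and $j_3\big((d_1d_2-w_0^2)/(d_1d_2-w^2)\big)^{1/2}$. Put
$u=w-w_0$ and $\sigma=1$.
\item If $B$ is commutative, then $B=E\otimes_FK_1$. Put $u=j_3$, and let
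$\sigma$ generate $\mathrm{Gal}(B/E)$. Here $w=w_0(1-u^2/d_2)^{1/2}$.
\end{itemize}
In both cases $j_2$ is recovered from $u$ by a convergent power series.

We prove the proposition by induction on the largest multiplicity $m$ of $B$
as a composition factor of $V_k$, for $k$ in the support of $f$. If $m=0$,
then $\rho_\gamma=\rho$ on the support for $\gamma$ near $1$. Otherwise we may
assume that $f$ is supported close to a point $k_0$ of multiplicity $m$.

For $k=k_0g$ near $k_0$, regard $V_k$ as $V_{k_0}$ with $j_2$ replaced by
$gj_2g^{-1}$. The summand on which $w$ is close to conjugates of $w_0$ is a
$B$-space of dimension $m$. Projecting a fixed basis to it, we obtain an
analytic map $k\mapsto u(k)$ to the space $\mathfrak s$ of
$\sigma$-semilinear endomorphisms of $B^m$. The element $u(k_0)$ is nilpotent.
The map is a submersion at $k_0$, because it has a local section: perturb $u$,
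form the new $j_2'$, and take $g=(1+j_2'j_2^{-1})/2$. In the same way, up to
conjugation in $D$, the $\gamma$ near $1$ correspond to the small elements of
\[
\{u'\in D: u'b=b^\sigma u'\text{ for all }b\in B\}.
\]
Regularity means that $B$ and $u'$ generate an algebra of dimension $2n$, so
it is invariant under scaling $u'$ by $F^\times$.

Let $\nu$ be the order of $\sigma$. Form the reduced characteristic
polynomials over $E$ of $u'^\nu$ in the centralizer of $E$ in $D$, and of
$u^\nu$ in $\End_E(B^m)$. Let $\kappa(u',u)$ be $|\cdot|_E^{-1/4}$ of their
resultant. In \eqref{eq:resultant}, only differences of roots near the same
conjugate of $w_0$ vary in absolute value. Hence $\rho_\gamma(k)$ is a
constant multiple of $\kappa(u',u(k))$. The function $\kappa$ is invariant
under conjugation of $u$ by $\GL_m(B)$, and
$\kappa(\pi u',\pi u)=q^{nm}\kappa(u',u)$.

For $\phi\in C_c^\infty(\mathfrak s,\QQ)$ and regular $u'$ put
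$I(u',\phi)=\int\phi(u)\kappa(u',u)\,du$. Then
\begin{equation}\label{eq:scale}
I(\pi u',\phi)=I(u',S\phi),\qquad
(S\phi)(u)=q^{m(\mu-m)\dim_FB}\phi(\pi u).
\end{equation}
There is also a point $k_1$ of multiplicity $m$ with $u(k_1)=0$. After
scaling, any $\phi$ is the pushforward of a test function supported near
$k_1$. This has three consequences.
\begin{enumerate}
\item[(a)] $I(u',\phi)$ is $p$-adically bounded as $u'\to0$.
\item[(b)] If $m<\mu$ or $\phi(0)=0$, then $I(0,\phi)$ is defined by analytic
continuation. It is invariant under conjugation and under $S$.
\item[(c)] If $\phi$ vanishes on the nilpotent cone, then
$I(u',\phi)\to I(0,\phi)$ in $\QQ_p$, by induction.
\end{enumerate}

\smallskip\noindent\textbf{Step 3: Scaling.}
Let $\phi$ be the pushforward of $f$. If $m=\mu$, our hypothesis gives
$\phi(0)=0$. The nilpotent cone has finitely many orbits, classified by Jordan
type. The coinvariants of the test functions on the orbit of $u$ have
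dimension at most one. On them $\phi\mapsto\phi(\pi\,\cdot)$ acts as
$|\det\mathrm{Ad}(g)|_F^{-1}$, where $gug^{-1}=\pi u$ and the determinant is
taken on the Lie algebra of the centralizer of $u$. Choose generators $v_i$ of
the Jordan blocks and let $g$ multiply $u^lv_i$ by $\pi^l$. That Lie algebra
is spanned by maps $v_i\mapsto bu^lv_j$, on which $\mathrm{Ad}(g)$ acts as
$\pi^l$. So the scalar is a non-negative power of $q$, and a positive power if
$u\ne0$.

Thus $S$ acts by a positive power of $q$ for every orbit, except for the zero
orbit when $m=\mu$, which we can omit. Filtering the cone by orbits, we find a
polynomial $P(T)=\prod_i(T-q^{l_i})$ with all $l_i>0$ such that
\[
P(S)\phi=\phi_1+\sum_j(\phi_j'\circ\mathrm{Ad}(g_j)-\phi_j'),
\]
where $\phi_1$ vanishes on the cone, and $\phi_j'(0)=0$ if $m=\mu$. Write
$P=\sum_ic_iT^i$ and $\Delta(u')=I(u',\phi)-I(0,\phi)$. By \eqref{eq:scale},
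(b) and (c),
\[
\sum_ic_i\,\Delta(\pi^iu')=I(u',\phi_1)-I(0,\phi_1)\longrightarrow0 .
\]
By (a), $\ell=\limsup_{u'\to0}|\Delta(u')|_p$ is finite. The leading
coefficient of $P$ is $1$ and the others are divisible by $q$. Hence
$\ell\le|q|_p\,\ell$, and so $\ell=0$.
\end{proof}

\end{document}
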